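\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\e}{\varepsilon}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}
\newcommand{\hK}{\widehat{K}}
\DeclareMathOperator{\mab}{M}
\DeclareMathOperator{\hh}{H}
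\DeclareMathOperator{\jj}{J}
\DeclareMathOperator{\ii}{I}
\DeclareMathOperator{\en}{E}
\DeclareMathOperator{\rr}{R}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bI}{\overline{\mathrm{I}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}
\renewcommand{\themaincor}{\Alph{maincor}}

\title[Optimal destabilization through generic limits]{Optimal destabilization of polarized klt pairs\\ through generic limits of potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a compactness theorem for Non-Archimedean potentials of bounded entropy on a polarized klt pair: every sequence has a \emph{generic limit}, which retains all the energy functionals and does not increase the entropy. It follows that the stability threshold of any such pair is attained. Hence the strict positivity of the Non-Archimedean Mabuchi functional on potentials of finite energy implies its uniform positivity, also equivariantly. For manifolds this implication was obtained by Boucksom and Jonsson through the existence of cscK metrics, and they asked for an algebraic argument and for a singular version. We deduce that $\hK$-stable klt varieties admit singular cscK metrics, and we show that the implication fails for log canonical pairs.
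\end{abstract}

\maketitle

\section{Introduction}

When a polarized variety is not uniformly $K$-stable, one would like a single degeneration to witness this. The next result says that such a witness always exists among Non-Archimedean potentials of finite energy, for every polarization and for all klt singularities.

\begin{mainthm}[$\hK$-stability is uniform]\label{thmA}
Let $(X,B)$ be a complex projective klt pair and let $L\to X$ be an ample line bundle. Let $\G\subset\Aut(X,B,L)$ be a closed subgroup and let $\T\subset\G$ be a central torus containing the fiberwise scalings. Then the following are equivalent:
\begin{itemize}
\item[i)] $\mab(\f)\geq0$ for all $\f\in\cE^{1,\G}$, with equality only if $\f\in\cP_\T$;
\item[ii)] there is $\sigma>0$ such that $\mab(\f)\geq\sigma\jj_\T(\f)$ for all $\f\in\cE^{1,\G}$.
\end{itemize}
In particular every $\hK$-stable polarized klt pair is uniformly $K$-stable.
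\end{mainthm}

Let us explain the notation. All the spaces and functionals of this paper are Non-Archimedean, so we drop the usual superscripts. The space $\cE^1$ of potentials of finite energy is the completion of the space $\cH$ of ample test configurations, $\cE^{1,\G}$ is its $\G$-invariant part, and $\mab$ is the Mabuchi functional. The set $\cP_\T$ consists of the real product test configurations induced by $\T$, and $\jj_\T$ is the $\jj$-functional minimized over the twists by $\T$. When $\G=\T$ is the group of scalings, $\cP_\T$ is the set of constants, and $(i)$ is called \emph{$\hK$-stability}. When $\G$ is reductive and $\T$ is the identity component of its center, $(ii)$ implies $\G$-uniform $K$-stability in the sense of~\cite{His16, Li22b}.
\smallskip

We now recall what was known. For a smooth $X$, Trusiani~\cite{Tru26} proved that $\Aut^\circ(X,L)$-uniform $K$-stability is equivalent to the existence of a constant scalar curvature K\"ahler (cscK) metric. Ordinary $K$-polystability is not enough, by a recent example of Liu (see~\cite[\S3]{TZ26}), so the witness cannot always be a test configuration. For a smooth $X$ with $B=0$ and a reductive $\G$, Theorem~\ref{thmA} is essentially due to Boucksom and Jonsson~\cite[Thm.~A, Thm.~B]{BJ26}. Their proof passes through geodesic rays and the existence of a cscK metric. In the introduction of~\cite{BJ26} they ask for a direct algebraic proof, and they point to klt pairs as a further challenge. The first question is raised again after~\cite[Cor.~B]{Tru26}. Several \emph{uniform} notions have been compared algebraically in~\cite{Tru26, Pap26}.

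For log Fano pairs there is an algebraic theory. Blum and Jonsson~\cite{BlJ20} showed that the $\delta$-invariant is computed by a valuation, and this is the starting point for the theorem of Liu, Xu and Zhuang~\cite{LXZ22} that $K$-stability is uniform. For other polarizations, valuations have to be replaced by measures on the space of valuations~\cite{BJ23}.

\subsection*{Compactness of potentials with bounded entropy}
The analytic theory rests on the strong compactness of the sublevel sets of the entropy~\cite{BBEGZ19}. Its literal Non-Archimedean analogue is false. Indeed, if $x_i$ are distinct points of a curve, the Dirac masses at $\ord_{x_i}$ have the same entropy and the same positive energy, but they converge weakly to the Dirac mass at the trivial valuation. Our main result is a substitute. We write $\mab=\hh+\rr+\overline S\en$, where $\hh$ is the entropy, $\rr$ is the Ricci energy and $\en$ is the Monge-Amp\`ere energy.

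\begin{mainthm}[Existence of generic limits]\label{thmB}
In the setting of Theorem~\ref{thmA}, let $\f_i\in\cE^{1,\G}$ be a sequence such that $|\sup\f_i|$ and $\hh(\f_i)$ are bounded. Then there is $\f\in\cE^{1,\G}$ such that, along a subsequence,
\begin{itemize}
\item[i)] $\sup\f_i\to\sup\f$, $\en(\f_i)\to\en(\f)$ and $\rr(\f_i)\to\rr(\f)$;
\item[ii)] $\jj_\T(\f_i)\to\jj_\T(\f)$;
\item[iii)] $\hh(\f)\leq\lim_i\hh(\f_i)$.
\end{itemize}
\end{mainthm}

The potential $\f$ is in general not a cluster point of the sequence. It is a \emph{generic limit} in the sense of Definition~\ref{def:limit}. In the example above it corresponds to $\ord_x$ for a suitable point $x$.

\subsection*{How Theorem~\ref{thmB} implies Theorem~\ref{thmA}}
Theorem~\ref{thmB} makes the direct method of the calculus of variations available. It gives the following statement, of which Theorem~\ref{thmA} is an immediate consequence.

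\begin{maincor}[Optimal destabilization]\label{corA}
In the setting of Theorem~\ref{thmA}, assume that $\mab$ vanishes on $\cP_\T$ and that $\cE^{1,\G}\neq\cP_\T$. Then the stability threshold
$$
\sigma_{\G,\T}(X,B,L):=\inf\left\{\frac{\mab(\f)}{\jj_\T(\f)}\ :\ \f\in\cE^{1,\G}\setminus\cP_\T\right\}
$$
is attained.
\end{maincor}

The first assumption is the vanishing of the Futaki invariant on $\T$, and it is empty for the group of scalings. No sign is required of the threshold.

Following~\cite{BJ26}, we call $(X,B,L)$ \emph{$\hK$-polystable} if $\mab\geq0$ on $\cE^1$, with equality only at real product test configurations, for arbitrary tori. The last point of the next result combines Theorem~\ref{thmA} with the recent analytic work in~\cite{FHX26, Liu26}.

\begin{maincor}\label{corB}
Let $(X,B,L)$ be a $\hK$-polystable polarized klt pair.
\begin{itemize}
\item[i)] It is $\T$-uniformly $K$-stable for every maximal torus $\T\subset\Aut^\circ(X,B,L)$.
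\item[ii)] If $\Aut^\circ(X,B,L)$ is reductive, it is $\Aut^\circ(X,B,L)$-uniformly $K$-stable.
\item[iii)] If it is $\hK$-stable and $B=0$, then $c_1(L)$ contains a singular cscK metric.
\end{itemize}
\end{maincor}

\subsection*{Outline of the proof of Theorem~\ref{thmB}}
The key step is Proposition~\ref{prop:key}. It says that all the normalized potentials with entropy at most $C$ lie within distance $O(N^{-1/(n+1)})$ of a \emph{bounded family} of test configurations of exponent $N$, where $n=\dim X$. We build the approximation from multiplier ideals, as in~\cite{BFJ16, BBJ21}. It can lie above $\f$ by a small multiple of the log discrepancy, and the entropy controls this error. On a singular variety it can also lie below $\f$ along a fixed divisor, and the Chern-Levine-Nirenberg inequality controls this second error.

A sequence in a bounded family has a generic limit in the sense of de Fernex-Musta\c t\u a and Koll\'ar~\cite{dFM09, Kol08}, and this limit preserves intersection numbers and discrepancies. As $N$ grows, these limits form a Cauchy sequence in $\cE^1$, which defines $\f$. The idea of combining generic limits with a uniform approximation in order to find minimizers is due to Blum~\cite{Blu18}. It was applied to single valuations in~\cite{Blu18, BlJ20}.

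\subsection*{The log canonical setting}
The klt assumption cannot be weakened.

\begin{mainthm}\label{thmC}
There is a polarized log canonical surface pair $(X,B,L)$, with $X$ smooth, that is $\hK$-stable and not uniformly $K$-stable. Its stability threshold is zero and is not attained.
\end{mainthm}

Hattori~\cite{Hat21} used the boundary of the $J$-stable cone to produce $K$-stable log canonical pairs that are not uniformly $K$-stable. We use the same mechanism. The additional point is the strict positivity on the whole of $\cE^1$.

\subsection*{What is not proved here}
These results complement the Yau-Tian-Donaldson theorems of~\cite{BJ26, Tru26} and do not supersede them. When $\Aut^\circ(X,L)$ reduces to the scalings, Theorem~\ref{thmA} answers the question of Boucksom and Jonsson in full. In the presence of automorphisms it gives the equivariant uniform inequalities. We do not prove that $\hK$-polystability forces the automorphism group to be reductive, nor the uniform inequality for non-invariant potentials.

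\subsection*{Structure of the paper}
Section~\ref{sec:2} lists the facts that we take from the literature. The uniform approximation is proved in Section~\ref{sec:3}. Generic limits are defined in Section~\ref{sec:4} and constructed in Section~\ref{sec:5}, where Theorem~\ref{thmB} is proved. Section~\ref{sec:6} contains the proofs of Theorem~\ref{thmA}, of the two corollaries and of Theorem~\ref{thmC}.

\section{Preliminaries}\label{sec:2}
Throughout, $X$ is a normal complex projective variety of dimension $n\geq1$, $L$ is an ample line bundle and $V=L^n$. The pair $(X,B)$ is klt, except in subsection~\ref{ssec:lc}.

\subsection{Potentials of finite energy}\label{ssec:E1}
We follow~\cite{BJ22}. The Berkovich space $\Xan$ for the trivial absolute value is a compact space of semivaluations. It contains the dense subset $\Xdiv$ of the valuations $c\ord_F$, where $c\in\Q_{\geq0}$ and $F$ is a prime divisor over $X$. For a section $s$ we set $\log|s|(v):=-v(s)$. The elements of $\cH$ are the functions
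\begin{equation}\label{eqn:FS}
\p=\frac1m\max_j\left(\log|s_j|+\lambda_j\right),
\end{equation}
where $\lambda_j\in\Z$ and the $s_j\in H^0(X,mL)$ are finitely many non-zero sections without common zeros.

Let $\tau$ be the coordinate of $\A^1\subset\P^1$. For $v\in\Xdiv$ let $\hat v$ be its $\C^*$-invariant extension to $X\times\P^1$ with $\hat v(\tau)=1$. The fractional ideal $\fa=\sum_j\tau^{-\lambda_j}(s_j)$ on $X\times\A^1$ is trivial outside $X_0=\{\tau=0\}$, and $\hat v(\fa)=-m\p(v)$. On any model $\cZ\to X\times\P^1$ where $\fa$ becomes invertible we get a $\Q$-divisor $D_\p$, supported over $X_0$, with $\p(v)=\hat v(D_\p)$. Omitting pullbacks, one has
\begin{equation}\label{eqn:inter}
\begin{gathered}
\en(\p)=\frac{(L+D_\p)^{n+1}}{(n+1)V},\qquad
\rr(\p)=\frac{(K_X+B)\cdot(L+D_\p)^n}{V},\\
\int\p'\MA(\p)=\frac{D_{\p'}\cdot(L+D_\p)^n}{V}.
\end{gathered}
\end{equation}
The probability measure $\MA(\p)$ is supported on a finite subset of $\Xdiv$, and $\MA(0)$ is the Dirac mass at the trivial valuation.

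A potential $\f\in\cE^1$ is the limit of a decreasing net in $\cH$ along which $\en$ is bounded below. It is upper semicontinuous and attains its maximum at the trivial valuation. The space $\cE^1$ is stable under maxima, and $\en$, $\rr$ and $\MA$ extend to it. We set
\begin{gather*}
\jj(\f):=\sup\f-\en(\f),\qquad \ii(\f,\p):=\int(\f-\p)\big(\MA(\p)-\MA(\f)\big),\\
\bI(\f,\p):=\ii(\f,\p)+|\sup\f-\sup\p|,
\end{gather*}
and we denote by $d_1$ the Darvas metric on $\cE^1$. We will use the following facts. For the first four see~\cite{BJ22} and~\cite[\S5]{BJ25}.
\begin{itemize}
\item[(P1)] $\en(\p)-\en(\f)\leq\int(\p-\f)\MA(\f)$. If $\f\leq\p$, then $d_1(\f,\p)=\en(\p)-\en(\f)$.
\item[(P2)] $\jj(\f)$, $\ii(\f,0)$ and $\ii(\f,0)-\jj(\f)$ are comparable up to dimensional constants, and they vanish only on constants.
\item[(P3)] $d_1$ and $\bI$ have the same bounded sets and are uniformly equivalent on them. A decreasing net with limit in $\cE^1$ converges for $d_1$.
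\item[(P4)] The functionals $\sup$, $\en$, $\rr$ and $(\f,\p)\mapsto\int\p\MA(\f)$ are bounded and uniformly continuous on bounded sets.
\item[(P5)] $(\cE^1,d_1)$ is complete.
\end{itemize}
By~\cite[\S5]{BJ25}, (P5) is equivalent to the envelope property. The latter is proved in~\cite{BJ22} for smooth varieties, and in~\cite{FHX26} for unibranch, hence for normal, varieties.

Applying (P1) to the pairs $\f\leq\max(\f,\p)$ and $\p\leq\max(\f,\p)$, we obtain
\begin{equation}\label{eqn:d1}
d_1(\f,\p)\leq\int(\p-\f)_+\MA(\f)+\int(\f-\p)_+\MA(\p).
\end{equation}

\subsection{Entropy and the Mabuchi functional}\label{ssec:ent}
As in~\cite{BJ23}, let $A:\Xan\to[0,+\infty]$ be the greatest lower semicontinuous (lsc) extension of the log discrepancy $A_{X,B}$ from $\Xdiv$. By maximality,
\begin{equation}\label{eqn:lsc}
f\ \text{ lsc and }\ f\leq A\ \text{ on }\Xdiv\quad\Longrightarrow\quad f\leq A\ \text{ on }\Xan.
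\end{equation}
The entropy and the Mabuchi functional are
$$
\hh(\f):=\int A\,\MA(\f),\qquad \mab:=\hh+\rr+\overline S\en,\qquad \overline S:=-\frac nV(K_X+B)\cdot L^{n-1}.
$$
The functionals $\mab$ and $\jj$ are translation invariant, and they are homogeneous of degree one for the scaling $(c\cdot\f)(v)=c\f(v/c)$. On test configurations $\mab$ is at most the Donaldson-Futaki invariant~\cite{BHJ17}.

We fix a projective log resolution $\pi:Y\to X$ of $(X,B)$, and we set
$$
T(v):=\sup\{v(s)/m\ :\ m\geq1,\ 0\neq s\in H^0(X,mL)\}.
$$
Since $(X,B)$ is klt, there is a constant $C_0$ such that
\begin{equation}\label{eqn:klt}
A_Y\leq C_0A\quad\text{and}\quad T\leq C_0A\qquad\text{on }\Xdiv.
\end{equation}
The first inequality holds because the crepant boundary on $Y$ has simple normal crossing support and coefficients less than $1$. The second one is the positivity of the $\alpha$-invariant~\cite[\S9]{BHJ17}.

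\subsection{Twists}\label{ssec:twist}
Let $\T\subset\G$ be as in Theorem~\ref{thmA}, and let $N_\Q\subset N_\R$ be the spaces of rational and real cocharacters of $\T$. A $\T$-invariant $\p\in\cH$ can be written as in~\eqref{eqn:FS} with eigensections $s_j$, of weights $\alpha_j$. Its twist $\xi\star\p$ by $\xi\in N_\R$ is obtained by replacing $\lambda_j$ with $\lambda_j+\langle\alpha_j,\xi\rangle$.

We recall the standard properties of this operation~\cite{His16, Li22a, Li22b, BJ26, HL25}. It extends to an action of $N_\R$ on $\cE^{1,\G}$ by $d_1$-isometries, with
$$
d_1(\xi\star\f,\xi'\star\f)\leq C|\xi-\xi'|
$$
for a constant $C$ independent of $\f$. The fiberwise scalings act by adding constants. If $\f_\xi:=\xi\star0$, then $\xi\mapsto d_1(\f_\xi,0)$ is a norm on $N_\R$. The map $\xi\mapsto\mab(\f_\xi)$ is linear, and
\begin{equation}\label{eqn:twist}
\mab(\xi\star\f)=\mab(\f)+\mab(\f_\xi),\qquad \xi\in N_\Q.
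\end{equation}
For test configurations,~\eqref{eqn:twist} is the classical formula involving the Futaki invariant. It extends to invariant potentials of finite energy by density, because a twist changes the log discrepancy of invariant valuations by a continuous function. We set
$$
\cP_\T:=\{\f_\xi:\xi\in N_\R\},\qquad \jj_\T(\f):=\inf_{\xi\in N_\R}\jj(\xi\star\f)=\inf_{\xi\in N_\Q}\jj(\xi\star\f).
$$

\begin{lem}\label{lem:JT}
Let $r>0$ and let $\f\in\cE^{1,\G}$ satisfy $\jj(\f)\leq r$ and $d_1(\f,0)\leq r$. Then $\jj_\T(\f)$ is the minimum of $\jj(\xi\star\f)$ over the compact ball $K_r:=\{\xi:d_1(\f_\xi,0)\leq2r\}$. In particular $\jj_\T$ vanishes exactly on $\cP_\T$.
\end{lem}
\begin{proof}
It is enough to consider those $\xi$ with $\jj(\xi\star\f)\leq r$. Using the scalings we can also assume that $\sup(\xi\star\f)=0$, so that $d_1(\xi\star\f,0)=\jj(\xi\star\f)$. Then
$$
d_1(\f_\xi,0)\leq d_1(\xi\star0,\xi\star\f)+d_1(\xi\star\f,0)\leq2r.
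$$
The minimum exists by continuity, and the last claim follows from (P2).
\end{proof}

\section{Uniform approximation by test configurations}\label{sec:3}
For $N$ large, let $\cH_N\subset\cH$ be the set of potentials $N^{-1}\max_j(\log|s_j|+\lambda_j)$, where $(s_j)$ is a basis of $H^0(X,NL)$ and the $\lambda_j$ are integers with $|\lambda_j|\leq N^2$. This section is devoted to the following estimate.

\begin{prop}\label{prop:key}
For every $C>0$ there are constants $C'$ and $N_0$ with the following property. If $\f\in\cE^{1,\G}$ satisfies $|\sup\f|\leq C$ and $\hh(\f)\leq C$, then $d_1(\f,0)\leq C'$, and for every $N\geq N_0$ there is a $\G$-invariant $\p\in\cH_N$ with
$$
d_1(\f,\p)\leq C'N^{-1/(n+1)}.
$$
\end{prop}

We first show that potentials of finite energy grow sublinearly with respect to the log discrepancy. This will allow us to truncate them uniformly.

\begin{lem}\label{lem:growth}
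Let $\f\in\cE^1$ and set $g:=\sup\f-\f$. At every point of $\Xan$ where $A$ is finite,
$$
g\leq C_0A\qquad\text{and}\qquad g^{1+1/n}\leq4C_0\jj(\f)^{1/n}A.
$$
\end{lem}
\begin{proof}
By (P3) and (P4) we can assume that $\f\in\cH$, and then that $\sup\f=0$. By~\eqref{eqn:lsc} it is enough to consider a point $v\in\Xdiv$ with $a:=-\f(v)>0$. From~\eqref{eqn:FS} we see that $a\leq T(v)$, so~\eqref{eqn:klt} gives the first inequality.

Let $\nu$ be the limiting distribution of the vanishing orders $v(s)/m$ on $H^0(X,mL)$. Consider the Okounkov body of $L$ for a flag that starts with the divisor defining $v$. Then $\nu$ is the image of the normalized Lebesgue measure of this body under a linear function whose range is $[0,T(v)]$, see~\cite{LM09}. A homothety centered at a point where this function vanishes gives
$$
\nu([0,x])\geq\big(x/T(v)\big)^n\qquad\text{for }0\leq x\leq T(v).
$$
By~\cite{BJ25}, $\en(\f)$ is the volume, i.e.\ the asymptotic mean weight, of the filtration
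$$
\chi(s):=\inf_{w\in\Xdiv}\big(w(s)+m\f(w)\big),\qquad s\in H^0(X,mL).
$$
Taking for $w$ the trivial valuation and then $v$, we get $\chi(s)\leq\min(0,v(s)-ma)$. Hence
$$
\jj(\f)=-\en(\f)\geq\int(a-x)_+\,d\nu(x)\geq\frac a2\left(\frac{a}{2T(v)}\right)^n.
$$
Thus $a^{1+1/n}\leq4\jj(\f)^{1/n}T(v)$, and we conclude by~\eqref{eqn:klt}.
\end{proof}

Pick a very ample line bundle $H$ on $Y$ and set $P:=K_Y+(n+1)H$, which is globally generated. As $\pi^*L$ is big, there are $m_0\geq1$ and a non-zero section $u_0$ of $m_0\pi^*L-P$. Multiplying $u_0$ by a non-zero section of $P$ we get
$$
s_0\in H^0(Y,m_0\pi^*L)=H^0(X,m_0L),\qquad v(u_0)\leq v(s_0)\ \text{ for all }v\in\Xdiv.
$$
For $m\geq1$, $\lambda\in\Z$ and $\f\in\cE^1$, consider the vector space
$$
F^\lambda_m(\f):=\left\{s\in H^0\big(X,(m+m_0)L\big):\ \lambda-v(s)\leq m\f(v)+C_0A(v)+1\ \text{ for all }v\in\Xdiv\right\}.
$$
It decreases with $\lambda$, and it is $\G$-invariant if $\f$ is.

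\begin{lem}\label{lem:sections}
Let $\f\in\cE^1$ with $\sup\f<0$, and let $m,t\geq1$ be integers. For every $v\in\Xdiv$ with $\f(v)\geq-t$, there are an integer $\lambda\in[-mt,0]$ and a section $s\in F^\lambda_m(\f)$ such that
$$
\lambda-v(s)\geq m\f(v)-v(s_0).
$$
\end{lem}
\begin{proof}
Write $\f$ as the limit of a decreasing net of negative potentials $\f_\gamma\in\cH$. For each $\lambda$ the finite-dimensional spaces $F^\lambda_m(\f_\gamma)$ decrease, and their intersection is $F^\lambda_m(\f)$. So there is an index $\gamma$ for which they equal $F^\lambda_m(\f)$ for all the integers $\lambda\in[-mt,0]$. As $\f_\gamma\geq\f$, we can assume that $\f\in\cH$.

Write $\f=r^{-1}\max_j(\log|s_j|+\lambda_j)$ with $\lambda_j\leq0$. Let $\fa=\sum_j\tau^{-\lambda_j}(\pi^*s_j)$, an ideal on $Y\times\A^1$, and let $\fb:=\cJ(\fa^{m/r})$ be its multiplier ideal. By $\C^*$-invariance $\fb=\bigoplus_{\lambda\leq0}\tau^{-\lambda}\fb_\lambda$ for ideals $\fb_\lambda\subset\cO_Y$. We use three standard properties of multiplier ideals~\cite[Ch.~9]{Laz04}.

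First, $\fa\otimes\cO(r\pi^*L)$ is globally generated. Nadel vanishing over $\A^1$, read weight by weight, gives
$$
H^q\big(Y,\cO_Y(K_Y+lH+m\pi^*L)\otimes\fb_\lambda\big)=0\qquad\text{for }q,l\geq1.
$$
By Castelnuovo-Mumford regularity, $\cO_Y(P+m\pi^*L)\otimes\fb_\lambda$ is globally generated.

Second, for $w\in\Xdiv$ the log discrepancy of $\hat w$ on $Y\times\A^1$ is $A_Y(w)+1$. Hence
$$
w(\fb_\lambda)-\lambda\geq\hat w(\fb)\geq-m\f(w)-A_Y(w)-1.
$$
By~\eqref{eqn:klt}, $u_0u\in F^\lambda_m(\f)$ for every section $u$ of $\cO_Y(P+m\pi^*L)\otimes\fb_\lambda$.

Third, subadditivity~\cite{DEL00} gives $\fa^m\subset\cJ(\fa^m)\subset\fb^r$, so that $\hat v(\fb)\leq-m\f(v)$. By global generation there are then $\lambda\leq0$ and a section $u$ as above with $v(u)-\lambda\leq-m\f(v)$. In particular $\lambda\geq m\f(v)\geq-mt$, and $s:=u_0u$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
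The constants $C_1,C_2,\dots$ below depend only on $C$ and on $(X,B,L)$. Set $g:=\sup\f-\f$. Lemma~\ref{lem:growth} gives $\ii(\f,0)=\int g\MA(\f)\leq C_0C$. By (P2) and (P3), both $\jj(\f)$ and $d_1(\f,0)$ are then bounded. The second inequality of the lemma yields
\begin{equation}\label{eqn:moment}
\int g^{1+1/n}\MA(\f)\leq C_1.
\end{equation}

\textbf{Step 1: the approximating potential.}
Assume for now that $\sup\f=-1$. Put $m:=N-m_0$ and $t:=\lceil N^{n/(n+1)}\rceil$, and define
$$
\p:=\max\Big\{-t,\ \frac1N\max_{-mt\leq\lambda\leq0}\ \max_{s\in F^\lambda_m(\f)}\big(\log|s|+\lambda\big)\Big\}.
$$
This function is $\G$-invariant and $-t\leq\p\leq0$. Choose a basis $(s_j)$ of $H^0(X,NL)$ adapted to the flag $F^0_m(\f)\subset\dots\subset F^{-mt}_m(\f)$. Let $\lambda_j$ be the largest $\lambda\in[-mt,0]$ with $s_j\in F^\lambda_m(\f)$, and set $\lambda_j=-Nt$ if there is none. As $NL$ is globally generated, $\p=N^{-1}\max_j(\log|s_j|+\lambda_j)$.

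\textbf{Step 2: the error from above.}
Set $\f^t:=\max(\f,-t)$. We have $\frac mN\f\leq\frac mN\f^t\leq\f^t+\frac{m_0t}{N}$. By the definition of $F^\lambda_m(\f)$, it follows that
$$
\p\leq\f^t+\frac{m_0t+1+C_0A}{N}
$$
on $\Xdiv$. Since $\p-\f^t$ is lsc, this holds on $\Xan$ by~\eqref{eqn:lsc}. Moreover
$$
\f^t-\f=(g-t+1)_+\leq(t-1)^{-1/n}g^{1+1/n}.
$$
Together with~\eqref{eqn:moment}, this gives
\begin{equation}\label{eqn:above}
\int(\p-\f)_+\MA(\f)\leq\frac{C_1}{(t-1)^{1/n}}+\frac{m_0t+1+C_0C}{N}.
\end{equation}

\textbf{Step 3: the error from below.}
Let $v\in\Xdiv$. If $\f(v)<-t$, then $\f(v)<\p(v)$. Otherwise Lemma~\ref{lem:sections} gives
$$
\p(v)\geq\frac{m\f(v)-v(s_0)}N\geq\f(v)-\frac{v(s_0)}N.
$$
Let $\rho:=\max(m_0^{-1}\log|s_0|,-l)\in\cH$, where the integer $l$ is so large that $m_0\rho=\log|s_0|$ on the finite support of $\MA(\p)$. On this support we then have $(\f-\p)_+\leq-m_0\rho/N$.

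Now $\int\rho\MA(0)=0$. Integration by parts writes $\int\rho\,(\MA(\p)-\MA(0))$ as a sum of $n$ terms, each of which is the difference of the integrals of $\p$ against two mixed Monge-Amp\`ere probability measures. As $-t\leq\p\leq0$, we get the Chern-Levine-Nirenberg inequality $-\int\rho\MA(\p)\leq nt$. Therefore
\begin{equation}\label{eqn:below}
\int(\f-\p)_+\MA(\p)\leq\frac{nm_0t}{N}.
\end{equation}

By~\eqref{eqn:d1},~\eqref{eqn:above},~\eqref{eqn:below} and the choice of $t$, we obtain $d_1(\f,\p)\leq C_2N^{-1/(n+1)}$. For a general value of $\sup\f$, we apply this to $\f-\sup\f-1$ and add to $\p$ an element of $N^{-1}\Z$ closest to $\sup\f+1$. This costs at most $1/N$. The weights are then bounded in absolute value by $N(t+C+2)$, which is at most $N^2$ for $N$ large.
\end{proof}

\section{Generic limits}\label{sec:4}
Choose a countable algebraically closed subfield $k\subset\C$ over which $X$, $B$, $L$, $\G$, $\T$ and their actions are defined. Fix a non-principal ultrafilter $\cU$ on $\N$. We say that a property holds for \emph{almost all} $i$ if it holds on an element of $\cU$. We denote by $\lim_\cU$ the limit along $\cU$ of a bounded real sequence.

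The ultrapower $\C^\N/\cU$ is an algebraically closed extension of $k$ whose cardinality is that of the continuum. We can thus fix an isomorphism $\C\simeq\C^\N/\cU$ over $k$. Each $a\in\C$ is then represented by a sequence $(a_{[i]})$ of complex numbers, and every sequence represents some $a\in\C$. For a polynomial $Q$ with coefficients in $k$,
\begin{equation}\label{eqn:los}
Q(a_1,\dots,a_l)=0\quad\Longleftrightarrow\quad Q\big((a_1)_{[i]},\dots,(a_l)_{[i]}\big)=0\ \text{ for almost all }i.
\end{equation}
Geometrically, let $S\subset\C$ be a finitely generated $k$-algebra. Then for almost all $i$ we obtain a complex point $b_i$ of $\Spec S$, and any given non-empty open subset of $\Spec S$ contains $b_i$ for almost all $i$.

Using bases defined over $k$, a section $s\in H^0(X,mL)$ has \emph{specializations} $s_{[i]}\in H^0(X,mL)$. For $\p$ as in~\eqref{eqn:FS} we set
$$
\p_{[i]}:=\frac1m\max_j\big(\log|(s_j)_{[i]}|+\lambda_j\big).
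$$

\begin{lem}\label{lem:transfer}
Let $\p,\p'\in\cH$ and $c\in\Q_{>0}$. The following statements hold for almost all $i$.
\begin{itemize}
\item[i)] $\p_{[i]}$ and $\p'_{[i]}$ lie in $\cH$, and the numbers $\sup\p$, $\en(\p)$, $\rr(\p)$, $\int\p'\MA(\p)$ and $\bI(\p,\p')$ do not change under specialization.
\item[ii)] If $c(\p-\p')\leq A$ on $\Xan$, then $c(\p_{[i]}-\p'_{[i]})\leq A$ on $\Xan$.
\end{itemize}
\end{lem}
\begin{proof}
Let $q:\cZ\to X\times\P^1$ be a $\C^*$-equivariant log resolution of the pair $(X\times\P^1,B\times\P^1+X_0)$ and of the ideals of $\p$ and $\p'$. Define $\Delta$ by
$$
K_\cZ+\Delta=q^*\big(K_{X\times\P^1}+B\times\P^1+X_0\big).
$$
All these data spread out over $\Spec S$ for some finitely generated $k$-algebra $S\subset\C$. After shrinking $\Spec S$, the sections are non-zero and have no common zeros on each fiber. After shrinking it again, each fiber of the spread-out of $\cZ$ is a log resolution of the specialized data, with the same coefficients for $\Delta$, $D_\p$ and $D_{\p'}$. Intersection numbers are constant in this smooth projective family. Thus $(i)$ follows from~\eqref{eqn:inter} and from $\sup\p=m^{-1}\max_j\lambda_j$.

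For $(ii)$ set $f:=c(\p-\p')$ and $D:=c(D_\p-D_{\p'})$. For $v\in\Xdiv$, the number $A(v)$ is the log discrepancy of $\hat v$ with respect to $(\cZ,\Delta)$. Hence
\begin{equation}\label{eqn:sublc}
A(v)-f(v)=A_{\cZ,\Delta+D}(\hat v).
\end{equation}
The valuation attached to a component of the central fiber of $\cZ$ is a multiple of some $\hat v$~\cite[\S4]{BHJ17}. So $f\leq A$ forces these components to have coefficients at most $1$ in $\Delta+D$. The other coefficients are less than $1$, as $(X,B)$ is klt. The same bounds hold on the fiber over $b_i$, where the simple normal crossing pair is therefore sub-log canonical. Formula~\eqref{eqn:sublc} on that fiber gives the desired inequality on $\Xdiv$, and~\eqref{eqn:lsc} extends it to $\Xan$.
\end{proof}

Since $\bI$ separates points, $\p=\p'$ if and only if $\p_{[i]}=\p'_{[i]}$ for almost all $i$. In particular the specializations do not depend, for almost all $i$, on the presentation~\eqref{eqn:FS}.

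\begin{defi}\label{def:limit}
Let $(\f_i)$ be a bounded sequence in $\cE^{1,\G}$. A potential $\f\in\cE^{1,\G}$ is a \emph{generic limit} of $(\f_i)$ if for every $\e>0$ there is a $\G$-invariant $\p\in\cH$ such that
$$
d_1(\f,\p)<\e\qquad\text{and}\qquad d_1(\f_i,\p_{[i]})<\e\ \text{ for almost all }i.
$$
\end{defi}

\begin{lem}\label{lem:limit}
Let $\f$ be a generic limit of $(\f_i)$, and assume that $\hh(\f_i)$ is bounded. Then $F(\f)=\lim_\cU F(\f_i)$ for each of the functionals $F=\sup,\ \en,\ \rr,\ \jj_\T$, and
$$
\hh(\f)\leq\lim\nolimits_\cU\hh(\f_i).
$$
\end{lem}
\begin{proof}
For $F=\sup,\en,\rr$ we have $F(\p)=F(\p_{[i]})$ for almost all $i$, by Lemma~\ref{lem:transfer}. The claim then follows from the uniform continuity in (P4), by letting $\e\to0$ in Definition~\ref{def:limit}. The same argument gives
\begin{equation}\label{eqn:weak}
\int\p'\MA(\f)=\lim\nolimits_\cU\int\p'_{[i]}\MA(\f_i)\qquad\text{for all }\p'\in\cH,
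\end{equation}
because $\bI(\p'_{[i]},0)=\bI(\p',0)$, so that the $\p'_{[i]}$ stay in a bounded set.

Let $\xi\in N_\Q$. The weight spaces of $\T$ are defined over $k$, hence $(\xi\star\p)_{[i]}=\xi\star\p_{[i]}$ for every invariant $\p\in\cH$ and almost all $i$. As twists are isometries, $\xi\star\f$ is a generic limit of $(\xi\star\f_i)$. By the first part, which did not use the entropy bound,
$$
\jj(\xi\star\f)=\lim\nolimits_\cU\jj(\xi\star\f_i).
$$
Choose $r$ such that Lemma~\ref{lem:JT} applies to $\f$ and to all the $\f_i$. The functions $\xi\mapsto\jj(\xi\star\f_i)$ are equicontinuous on the compact set $K_r$, and the rational points are dense in $K_r$. So the convergence along $\cU$ is uniform on $K_r$, and the minima converge. This is the claim for $\jj_\T$.

Finally, the functions $f=c(\p-\p')$ with $c\in\Q_{>0}$ and $\p,\p'\in\cH$ are uniformly dense in $C^0(\Xan)$~\cite{BJ22}. Since $A$ is lsc and $\MA(\f)$ is a Radon measure, $\hh(\f)$ is the supremum of $\int f\MA(\f)$ over all such $f$ with $f\leq A$. For each of them,~\eqref{eqn:weak} and Lemma~\ref{lem:transfer}$(ii)$ give
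\[
\int f\MA(\f)=\lim\nolimits_\cU\int c\big(\p_{[i]}-\p'_{[i]}\big)\MA(\f_i)\leq\lim\nolimits_\cU\hh(\f_i).\qedhere
\]
\end{proof}

\section{Existence of generic limits}\label{sec:5}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Proposition~\ref{prop:key} the sequence $(\f_i)$ is bounded. We are going to show that it has a generic limit. The theorem then follows from Lemma~\ref{lem:limit}, since the limits along $\cU$ of finitely many bounded real sequences are their limits along a common subsequence.

\textbf{Step 1: limits at a fixed exponent.}
Fix $l\geq1$. By Proposition~\ref{prop:key} there is an integer $N$, independent of $i$, and there are $\G$-invariant potentials
$$
\p_{l,i}=\frac1N\max_j\big(\log|s_{i,j}|+\lambda_{i,j}\big)\in\cH_N,\qquad d_1(\f_i,\p_{l,i})\leq\frac1l.
$$
The vector $(\lambda_{i,j})_j$ takes finitely many values, so it equals a fixed vector $(\lambda_j)_j$ for almost all $i$. Let $s_j\in H^0(X,NL)$ be the section represented by the sequence $(s_{i,j})_i$. Applying~\eqref{eqn:los} to the determinant, we see that $(s_j)_j$ is a basis. Hence
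$$
\p_l:=\frac1N\max_j\big(\log|s_j|+\lambda_j\big)
$$
lies in $\cH$, and $(\p_l)_{[i]}=\p_{l,i}$ for almost all $i$.

\textbf{Step 2: invariance.}
Let $g\in\G$. As $\G$ and its action are defined over $k$, the element $g$ has specializations $g_{[i]}\in\G$, and
$$
(g\cdot\p_l)_{[i]}=g_{[i]}\cdot\p_{l,i}=\p_{l,i}=(\p_l)_{[i]}
$$
for almost all $i$. Thus $g\cdot\p_l=\p_l$.

\textbf{Step 3: the Cauchy property.}
Let $l,l'\geq1$. By Lemma~\ref{lem:transfer} there is an index $i$ such that
$$
\bI(\p_l,0)=\bI(\p_{l,i},0),\qquad\bI(\p_l,\p_{l'})=\bI(\p_{l,i},\p_{l',i}).
$$
All the $\p_{l,i}$ lie in one bounded set, and $d_1(\p_{l,i},\p_{l',i})\leq1/l+1/l'$. By (P3), the sequence $(\p_l)$ is bounded and $\bI(\p_l,\p_{l'})\to0$ as $l,l'\to+\infty$. By (P3) again, it is a Cauchy sequence for $d_1$.

By (P5) it converges to some $\f\in\cE^1$, which is $\G$-invariant because $\G$ acts by isometries. For $l$ large, $\p_l$ satisfies the conditions of Definition~\ref{def:limit}. Hence $\f$ is a generic limit of $(\f_i)$.
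\end{proof}

\section{Optimal destabilization}\label{sec:6}

\subsection{The klt case}

\begin{proof}[Proof of Corollary~\ref{corA}]
Write $\sigma$ for the threshold. There is nothing to prove if $\sigma=+\infty$. Otherwise, by homogeneity we can pick $\f_i\in\cE^{1,\G}$ with $\jj_\T(\f_i)=1$, such that the numbers $\mab(\f_i)$ are finite and decrease to $\sigma$. By~\eqref{eqn:twist} and our assumption, rational twists and translations change neither $\mab$ nor $\jj_\T$. We can thus assume that $\jj(\f_i)\leq2$ and $\sup\f_i=0$.

The sequence $(\f_i)$ is then bounded, and so are $\en(\f_i)$ and $\rr(\f_i)$. It follows that $\sigma>-\infty$ and that
$$
0\leq\hh(\f_i)=\mab(\f_i)-\rr(\f_i)-\overline S\en(\f_i)
$$
is bounded. Theorem~\ref{thmB} provides $\f\in\cE^{1,\G}$ with $\jj_\T(\f)=1$ and $\mab(\f)\leq\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The implication $(ii)\Rightarrow(i)$ follows from Lemma~\ref{lem:JT}. Assume $(i)$. The linear map $\xi\mapsto\mab(\f_\xi)$ is non-negative, hence zero. If $\cE^{1,\G}=\cP_\T$ we are done. Otherwise, by Corollary~\ref{corA} the threshold equals $\mab(\f)/\jj_\T(\f)$ for some $\f\notin\cP_\T$, and this is positive by $(i)$.
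\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
In case $(i)$ we take $\G=\T$. In case $(ii)$ we take $\G=\Aut^\circ(X,B,L)$, and $\T$ is the identity component of its center. In both cases $\G$ contains a maximal torus $\T_1$ of $\Aut^\circ(X,B,L)$. By Theorem~\ref{thmA} it is enough to show that a $\G$-invariant real product test configuration $\f$ belongs to $\cP_\T$.

Let $\T'$ be a torus inducing $\f$. The stabilizer of $\f$ is the stabilizer of the associated weight filtration of the section ring. So it is a closed subgroup, which contains $\T'$ and $\T_1$. Since $\T_1$ is a maximal torus of this subgroup, one of its elements conjugates $\T'$ into $\T_1$. Hence $\f=\f_\xi$ for a unique real cocharacter $\xi$ of $\T_1$, which proves $(i)$. In case $(ii)$, the $\G$-invariance of $\f$ implies that $\xi$ is fixed by the Weyl group, so $\xi$ is central.

In case $(iii)$, Theorem~\ref{thmA} shows that $(X,L)$ is uniformly $K$-stable. By~\cite[App.~A]{FHX26}, uniform $K$-stability of a polarized klt variety implies that its Archimedean Mabuchi functional is coercive. By~\cite[Thm.~1.1]{Liu26}, for $n\geq2$ coercivity yields a metric in $c_1(L)$ with continuous potential that is K\"ahler of constant scalar curvature on the regular locus. The case $n=1$ is classical.
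\end{proof}

\subsection{The log canonical case}\label{ssec:lc}
The definitions of $A$ and $\mab$ in subsection~\ref{ssec:ent} make sense for log canonical pairs. We need the following facts from~\cite{BJ22, BJ23}, for $X$ smooth. The \emph{energy} of a probability measure $\mu$ on $\Xan$ is
$$
\|\mu\|_L:=\sup_{\p\in\cH}\Big(\en(\p)-\int\p\,d\mu\Big).
$$
The operator $\MA$ is a homeomorphism from $\cE^1/\R$ onto the space of measures of finite energy. The latter carries the strong topology, given by weak convergence together with convergence of the energy. If $\mu=\MA(\f)$ and $\theta:=K_X+B$, then $\|\mu\|_L=\ii(\f,0)-\jj(\f)$ and
\begin{equation}\label{eqn:beta}
\rr(\f)+\overline S\en(\f)=\nabla_\theta\|\mu\|:=\frac{d}{ds}\Big|_{s=0}\|\mu\|_{L+s\theta}.
\end{equation}
In particular $\nabla_\theta\|\cdot\|$ is strongly continuous. Finally, for a finite combination $\mu=\sum_jp_j\delta_{v_j}$ with $v_j\in\Xdiv$,
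\begin{equation}\label{eqn:legendre}
\|\mu\|_L=\sup_{(c_j)}\Big(\vol(\chi_c)-\sum_jp_jc_j\Big),
\end{equation}
where the $c_j$ are real numbers and $\chi_c$ is the filtration $\chi_c(s)=\min_j(v_j(s)+mc_j)$ on $H^0(X,mL)$.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $X$ be the blow-up of $\P^2$ at a point, with exceptional curve $F$, and let $h$ be the pullback of a line. Let $\Gamma\in|16h-10F|$ be a smooth curve transverse to $F$. We set
$$
B:=F+\tfrac12\Gamma,\qquad L:=3h-F,\qquad\text{so that}\qquad\theta=K_X+B\equiv5h-3F.
$$
The pair $(X,B)$ is log canonical, and $L$ and $\theta$ are ample.

\textbf{Step 1: the energy part is non-negative.}
We have $L^2=8$ and $\theta\cdot L=12$, so the class
$$
2\,\frac{\theta\cdot L}{L^2}\,L-\theta=4h
$$
is nef. If $\theta$ is replaced by $\theta+\e L$ with $\e>0$, this class becomes the ample class $4h+\e L$. By Chen's theorem on surfaces~\cite{Che00}, the $J$-equation for $\theta+\e L$ is then solvable in $c_1(L)$, and the associated functional is bounded below. Its slope along a test configuration $\p$ is $\nabla_{\theta+\e L}\|\MA(\p)\|$ by~\cite{BHJ19}, and this number is thus non-negative (see also~\cite{Hat21}). Letting $\e\to0$ and using the density of $\cH$, we obtain
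\begin{equation}\label{eqn:semistable}
\nabla_\theta\|\mu\|\geq0\qquad\text{for every }\mu\text{ of finite energy}.
\end{equation}

\textbf{Step 2: measures on the ray $\{t\ord_F:t\geq0\}$.}
Write $L+s\theta=ah-bF$, with $a=3+5s$ and $b=1+3s$. For $0\leq x\leq a-b$ we have $\vol(ah-bF-xF)=a^2-(b+x)^2$. Hence the limiting distribution of the vanishing orders along $F$ has the quantile function
$$
x_s(u)=\sqrt{(1-u)b^2+ua^2}-b,\qquad u\in[0,1].
$$
Let $\mu=\sum_jp_j\delta_{t_j\ord_F}$ with $t_j\in\Q_{\geq0}$. Let $t_\mu:[0,1]\to\R$ be the non-increasing function whose distribution is $\sum_jp_j\delta_{t_j}$. In~\eqref{eqn:legendre} we have $\vol(\chi_c)=\int_0^1\min_j(t_jx_s(u)+c_j)\,du$. By Kantorovich duality the supremum is the minimal transport cost for the cost function $tx$, and this minimum is attained by the decreasing coupling. Therefore
\begin{equation}\label{eqn:ray}
\|\mu\|_{L+s\theta}=\int_0^1t_\mu(u)\,x_s(u)\,du,\qquad\nabla_\theta\|\mu\|=\int_0^1t_\mu(u)\,y(u)\,du,
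\end{equation}
where
$$
y(u):=\frac{\partial x_s(u)}{\partial s}\Big|_{s=0}=3\left(\frac{1+4u}{\sqrt{1+8u}}-1\right).
$$
Note that $y(u)>0$ for $u>0$. As $u\to0$ we have $y(u)\sim24u^2$ and $x_0(u)\sim4u$.

\textbf{Step 3: the pair is not uniformly $K$-stable.}
The measure $\mu_u:=(1-u)\delta_{0\cdot\ord_F}+u\,\delta_{\ord_F}$ has zero entropy. By~\eqref{eqn:ray}, $\|\mu_u\|_L\sim2u^2$ and $\nabla_\theta\|\mu_u\|\sim8u^3$. When $x_0(u)$ is rational, $\mu_u$ is the Monge-Amp\`ere measure of the deformation to the normal cone of $F$ with parameter $x_0(u)$. By~\eqref{eqn:beta} and (P2), $\mab/\jj$ tends to $0$ along these test configurations. Their central fibers are reduced, so $\mab$ is their Donaldson-Futaki invariant.

\textbf{Step 4: the pair is $\hK$-stable.}
By~\eqref{eqn:semistable} we have $\mab\geq\hh\geq0$. Assume that $\mab(\f)=0$ and let $\mu=\MA(\f)$. Then $\int A\,d\mu=0$ and $\nabla_\theta\|\mu\|=0$.

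As $(X,F+\Gamma)$ is log canonical, $2A(v)\geq A_X(v)-v(F)\geq0$ on $\Xdiv$. The function equal to $A_X(v)-v(F)$ outside the closed set $F^{\mathrm{an}}$, and to $0$ on it, is lsc. So it is at most $2A$ by~\eqref{eqn:lsc}. A measure of finite energy does not charge the pluripolar set $F^{\mathrm{an}}$. Hence $A_X(v)=v(F)<+\infty$ for $\mu$-almost every $v$. By~\cite[\S5]{JM12} such a $v$ is a multiple of $\ord_F$. Thus $\mu$ is carried by the ray of Step 2.

Let $\mu_l$ be the image of $\mu$ under the map $t\mapsto\min(l,2^{-l}\lfloor2^lt\rfloor)$ of the ray. The elements of $\cH$ are non-increasing along the ray, so $\|\mu_l\|_L\leq\|\mu\|_L$. Moreover $\mu_l\to\mu$ weakly, and the energy is weakly lsc. Hence $\mu_l\to\mu$ strongly.

If $\f$ were not constant, there would be a dyadic number $t_0>0$ with $u_0:=\mu(\{t\geq t_0\})>0$. Then~\eqref{eqn:ray} would give
$$
\nabla_\theta\|\mu\|=\lim_{l\to+\infty}\nabla_\theta\|\mu_l\|\geq t_0\int_0^{u_0}y(u)\,du>0,
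$$
a contradiction. So $(X,B,L)$ is $\hK$-stable. By Step 3 its threshold is zero, and it is not attained.
\end{proof}

\end{document}
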